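\documentclass[12pt]{amsart}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb F}

\begin{document}

\title{Orthogonal Latin squares of even order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each odd prime $p$ we construct $p-1$ mutually orthogonal Latin squares
of order $p(p+1)$. Thus the number $N(n)$ of such squares of order $n$ exceeds
$\sqrt n-\frac32$ for infinitely many $n\equiv2\pmod4$. This is the order of
magnitude that Erd\H os asked for in general. A companion construction gives
$N(n)>n^{1/3}/(\log n)^{47}$ for almost all even $n$.
\end{abstract}

\maketitle

\section{Introduction}

Two Latin squares of order $n$ are orthogonal if laying one over the other
displays all $n^2$ ordered pairs of symbols. It is natural to ask for the
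largest number $N(n)$ of squares that can be pairwise orthogonal. For $n>1$
we have $N(n)\le n-1$, and finite fields give equality at prime powers.
Direct products then give MacNeish's bound $N(n)\ge q-1$, where $q$ is the
least prime power exactly dividing $n$, see \cite{M}. So one small factor is
enough to spoil the easy construction. When $n\equiv2\pmod4$ it does not
produce even one orthogonal pair, and Euler believed that there is none.

Bose, Shrikhande, and Parker \cite{BSP} showed that Euler was wrong for all
such $n>6$. Chowla, Erd\H os, and Straus \cite{CES} used Brun's sieve to prove
that $N(n)\gg n^{1/91}$. Wilson \cite{W} raised the exponent to $1/17$ by means
of his inequality
\begin{equation}
\label{eq:wilson}
N(mt+u)\ge\min\{N(m),N(m+1),N(t)-1,N(u)\}\qquad(0\le u\le t),
\end{equation}
in which $N(0)=N(1)=\infty$. Beth \cite{B} reached $1/14.8$, and Lu \cite{L}
obtained the following.

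\medskip
\noindent{\bf Theorem A}. {\it For all large $n$ we have
$N(n)\ge n^{1/14.3}-2$.}
\medskip

There is also much work on individual orders, recently by Rosin \cite{R}.
Erd\H os asked whether $N(n)\gg n^{1/2}$, see \cite[Problem 724]{Bl}. To
approach this through \eqref{eq:wilson} one needs consecutive integers that
both have nearly complete sets of squares, such as a Mersenne prime and the
next power of 2. No infinite supply of these is known.

We reach Erd\H os's exponent for an infinite family of even orders by a
direct construction.

\begin{theorem}
\label{thm:family}
If $p$ is an odd prime, then $N(p(p+1))\ge p-1$.
\end{theorem}

The case $p=5$ recovers the bound $N(30)\ge4$ of Abel and Todorov \cite{AT}.
We also get $N(132)\ge10$ and $N(182)\ge12$, where MacNeish's bound gives 2
and 1. The factorization of $p+1$ plays no role. Indeed, given any $d\ge2$,
take a large prime $p\equiv d-1\pmod{d^2}$. Then $n=p(p+1)$ satisfies
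\[
d\mid n,\qquad \gcd(d,n/d)=1,\qquad N(n)>\sqrt n-\tfrac32 .
\]
So no prescribed set of small factors is an obstruction to the bound
$N(n)\gg n^{1/2}$. In particular, with $d=2$, this bound holds for infinitely
many of Euler's orders. We know of no earlier unconditional result of this
kind.

A variant of the construction takes the place of the consecutive integers in
\eqref{eq:wilson}, and this lets us treat most even orders.

\begin{theorem}
\label{thm:most}
For all but $O(x/\log x)$ even integers $n\le x$ we have
\[
N(n)>\frac{n^{1/3}}{(\log n)^{47}}.
\]
\end{theorem}

Both theorems are unconditional. They do not answer Erd\H os's question for
every $n$. The first concerns a thin set of orders, and the second has
exponent $1/3$, allows exceptions, and says nothing about odd $n$.

\section{The set up}

Let $[k]=\{1,2,\dots,k\}$, and let $M,H$ be disjoint sets of sizes $m,w$.
A {\it $(k,m,w)$-array} is a list of words of length $k$ on the alphabet
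$M\cup H$ with this property: in any two positions, each ordered pair of
symbols outside $H\times H$ is shown by exactly one word, and no pair in
$H\times H$ is shown. We call $H$ the {\it hole}. (These are the usual
incomplete transversal designs.)

A $(k,n,0)$-array is the same thing as $k-2$ mutually orthogonal Latin squares
of order $n$, with two of the positions naming the row and the column.
Deleting positions from an array leaves an array. Also, we may fill the hole
by adjoining the words of a $(k,w,0)$-array on $H$. Thus if there is a
$(k,m,w)$-array, then
\begin{equation}
\label{eq:fill}
N(m+w)\ge\min\{k-2,N(w)\}.
\end{equation}

\begin{proposition}
\label{prop:arrays}
For each odd prime $p$ there is a $(p+1,p^2,p)$-array and there is a
$(p,p^2,p-1)$-array.
\end{proposition}

Since $N(p)=p-1$, Theorem \ref{thm:family} follows from the first array and
\eqref{eq:fill}. The two arrays together, having holes of coprime sizes, give
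the next result. Its proof is a case of the weighted form of Wilson's
construction due to Brouwer and van Rees \cite{BvR}.

\begin{corollary}
\label{cor:inflate}
If $p\le t$ are odd primes and $u$ is an integer with $p^2\le u\le(p-1)t$, then
\[
N(p^2t+u)\ge\min\{p-2,N(u)\}.
\]
\end{corollary}

\begin{proof}
Write $u=ap+b(p-1)$ with integers $a,b$ and $0\le b<p$. Then $a\ge0$ and
$a+b\le u/(p-1)\le t$. So a set of size $u$ can be split into disjoint sets
$H_c$, indexed by $c\in\F_t$, each of size $0$, $p-1$, or $p$. Fix a set $M$
of size $p^2$. For each $c$ there is an array ${\mathcal A}_c$ with $p$
positions, alphabet $M\cup H_c$, and hole $H_c$. It comes from Proposition
\ref{prop:arrays}, or from the field of order $p^2$ if $H_c$ is empty.

For each $c,d\in\F_t$ and each word of ${\mathcal A}_c$, make a new word as
follows. An entry $x\in M$ in position $i$ becomes $(x,ci+d)\in M\times\F_t$,
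and an entry in $H_c$ is unchanged. Now look at two positions $i\ne j$; these
are distinct modulo $t$. A pair of symbols $(x,y),(x',y')$ determines $c,d$
through $ci+d=y$ and $cj+d=y'$, and then $x,x'$ determine the word of
${\mathcal A}_c$. In a pair $h,(x',y')$ with $h$ in a hole, $h$ determines $c$,
then $y'$ determines $d$, and $h,x'$ determine the word. No word has two
entries from the holes. So we have a $(p,p^2t,u)$-array, and \eqref{eq:fill}
applies.
\end{proof}

It remains to find enough integers of the shape $p^2t+u$.

\begin{proposition}
\label{prop:primes}
For large $X$, all but $O(X/\log X)$ even integers $n\in(X,2X]$ can be written
as $n=p^2t+u$, where $p,t,u$ are primes with
\[
X^{1/3}(\log X)^{-140/3}<p\le t,\qquad p^2\le u\le(p-1)t.
\]
\end{proposition}

For such $n$ we have $N(u)=u-1\ge p-2$, so Corollary \ref{cor:inflate} gives
$N(n)\ge p-2>n^{1/3}/(\log n)^{47}$. Summing over dyadic intervals proves
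Theorem \ref{thm:most}.

\subsection{Sketch of the proofs}

If two members $i,j$ are deleted from $[p+2]$, the rank of a surviving member
$l$ is $l$, less 1 if $i<l$, and less 1 if $j<l$. So the rank is a sum of two
terms, one depending on $(l,i)$ and the other on $(l,j)$, and it takes each
value modulo $p$ once. The classical method of differences with infinite
points \cite{BSP}, \cite{W2} calls for differences with this property rather
than sums. A parabola lets us use sums: the slope of a chord is half the sum
of the slopes of the tangents at its ends. Working with the tangents gives a
hole of size $p$, and working with the chords gives a hole of size $p-1$.

Proposition \ref{prop:primes} resembles the theorem that almost all even
numbers are sums of two primes. But once $n$ and $p$ are given, $t$ is confined
to an interval whose length is only a power of $\log n$, so we average over
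$p$. We replace the primes $u$, and then the primes $t$, by a periodic model.
The first replacement uses exponential sums and the second uses Dirichlet
polynomials. For the model the count is elementary.

\section{The proof of Proposition \ref{prop:arrays}}

For distinct $l,i\in[p+2]$, let $s(l,i)=1$ if $i<l$ and $s(l,i)=0$ if $i>l$.
Put
\[
\epsilon_l(i)=\frac l2-s(l,i)\in\F_p .
\]

\begin{lemma}
\label{lem:rank}
If $i,j\in[p+2]$ are distinct, then $l\mapsto\epsilon_l(i)+\epsilon_l(j)$ is a
bijection from $[p+2]\setminus\{i,j\}$ to $\F_p$.
\end{lemma}

\begin{proof}
The sum is the residue of the integer $l-s(l,i)-s(l,j)$. This is the rank of
$l$ in $[p+2]\setminus\{i,j\}$, so it runs through $1,2,\dots,p$.
\end{proof}

We first construct the $(p+1,p^2,p)$-array. For a polynomial
$g=ax^2+bx+c$ over $\F_p$, where any coefficient may be 0, let
\[
V_i(g)=g(i),\quad D_i(g)=g'(i)\quad(i\in[p]),\qquad
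V_{p+1}(g)=a,\quad D_{p+1}(g)=-b.
\]
Let $1\le i<j\le p+1$. The kernel of the linear map $(V_i,V_j)$ is spanned by
$g_0=(x-i)(x-j)$ if $j\le p$, and by $g_0=x-i$ if $j=p+1$. In particular the
map is onto $\F_p^2$. In both cases
\begin{equation}
\label{eq:tangent}
D_i(g_0)=-D_j(g_0)\ne0.
\end{equation}

Take $M=\F_p\times\F_p$ and $H=\F_p\times\{*\}$. For each $l\in[p+2]$ and each
$g$, form the word whose entry in position $i\in[p+1]$ is
\[
\big(V_i(g),\,D_i(g)+\epsilon_l(i)\big)\ \hbox{ if }i\ne l,\qquad
\big(V_i(g),\,*\big)\ \hbox{ if }i=l.
\]
No word has two entries in $H$.

Suppose we prescribe the symbols $(y,z)$ and $(y',z')$, not both in $H$, in
positions $i<j$. Exactly $p$ polynomials $g$ have $V_i(g)=y$ and $V_j(g)=y'$.
By \eqref{eq:tangent} they can be indexed by $r\in\F_p$ so that
\[
D_i(g)=\alpha+r,\qquad D_j(g)=\beta-r,
\]
with $\alpha,\beta$ independent of $r$. If $z,z'\in\F_p$, we need $l\ne i,j$
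and
\[
z=\alpha+r+\epsilon_l(i),\qquad z'=\beta-r+\epsilon_l(j).
\]
By Lemma \ref{lem:rank} the sum of these equations holds for exactly one $l$,
and then both hold for exactly one $r$. If $z=*$, we need $l=i$, and the
second equation holds for exactly one $r$. The case $z'=*$ is the same. So in
each case exactly one word shows the prescribed pair.

We now construct the $(p,p^2,p-1)$-array. For $l\in[p+2]$ and $i\in[p]$ with
$i\ne l$, let $z_l(i)=\epsilon_l(i)-i$. For fixed $l$, the integers $i+s(l,i)$
increase strictly with $i$ and lie in $[2,p+1]$. Hence the residues $z_l(i)$
are distinct.

Take $M=\F_p^2$ and $H=\{*_b:b\in\F_p^\times\}$. There are two kinds of words.
For each $l\in[p+2]$, $b\in\F_p^\times$, and ${\bf v}\in\F_p^2$, a word of the
first kind has in position $i\in[p]$ the entry
\[
{\bf v}+b\big(z_l(i),\,z_l(i)^2\big)\ \hbox{ if }i\ne l,\qquad
*_b\ \hbox{ if }i=l.
\]
For each $c\in\F_p$ and ${\bf v}\in\F_p^2$, a word of the second kind has
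${\bf v}+(0,ci)$ in position $i$.

Again no word has two entries in $H$. If we prescribe $*_b$ in position $i$
and a member of $M$ in position $j$, then $l=i$ and $b$ are forced, and there
is exactly one choice of ${\bf v}$. So suppose we prescribe two members of
$M$ in positions $i,j$, with difference $(\delta,\delta')$. In a word of the
first kind with $l\ne i,j$ the difference is
\[
b\big(z_l(i)-z_l(j)\big)\cdot\big(1,\ \epsilon_l(i)+\epsilon_l(j)-i-j\big),
\]
whose first coordinate is not 0. In a word of the second kind it is
$(0,c(i-j))$. If $\delta\ne0$, then by Lemma \ref{lem:rank} exactly one $l$
gives the slope $\delta'/\delta$, and then $b$ and ${\bf v}$ are determined.
If $\delta=0$, then exactly one word of the second kind works. This proves
Proposition \ref{prop:arrays}.

\section{The proof of Proposition \ref{prop:primes}}

Let
\[
L=\log X,\quad Q=L^{28},\quad W=Q^5,\quad P=(X/W)^{1/3},\quad T=WP,\quad
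U=\lfloor PT/20\rfloor,
\]
so that $X=P^2T$ and $U\asymp P^2W$. In this section $p$, with or without a
subscript, is a prime in $(P,2P]$, while $t$ runs over the integers in
$(T/5,2T]$ and $u$ over the integers in $(U,2U]$. For large $X$, all such
$p,t,u$ satisfy the inequalities in Proposition \ref{prop:primes}. Note too
that if $n\in(X,2X]$, then $(n-u)/p^2$ always lies in $(T/5,2T]$.

Write $e(x)=e^{2\pi ix}$, let $\|x\|$ be the distance from $x$ to the nearest
integer, and let $d(h)$ be the number of divisors of $h$. We use the
Siegel--Walfisz theorem, the large sieve, and the mean value theorem for
Dirichlet polynomials, for all of which see \cite{IK}.

Let $\theta(m)=\log m$ if $m$ is prime and $\theta(m)=0$ otherwise. As in
Heath-Brown \cite{HB}, our model for $\theta$ is
\[
\lambda(m)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q(m),\qquad
c_q(m)=\sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}e(am/q).
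\]
This is a trigonometric polynomial whose frequencies are at least $Q^{-2}$
apart modulo 1, and whose coefficients have absolute sum at most $Q$.

Put $f=\theta-\lambda$, and let $Y$ be $T$ or $U$. For each fixed $A$, each
fraction $a/q$ with $q\le Q$, and each interval $I\subset[1,2Y]$, we have
\begin{equation}
\label{eq:SW}
\sum_{m\in I}f(m)e(am/q)\ll_A YL^{-A}.
\end{equation}
Indeed, with $a/q$ in lowest terms, both $\theta$ and $\lambda$ contribute the
main term $\mu(q)|I|/\varphi(q)$. The error for $\theta$ is covered by the
Siegel--Walfisz theorem, and the error for $\lambda$ is $O(Q^3)$ on summing
geometric series. Similarly,
$\sum_{m\le2Y}\lambda(m)^2=2Y\sum_{q\le Q}\mu(q)^2/\varphi(q)+O(Q^4)$, so that
\begin{equation}
\label{eq:L2}
\sum_{m\le2Y}f(m)^2\ll YL.
\end{equation}

For arithmetic functions $g,h$, let
\[
R_{g,h}(n)=\sum_{p^2t+u=n}(\log p)\,g(t)h(u).
\]
We want $R_{\theta,\theta}(n)>0$, and we have
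\begin{equation}
\label{eq:split}
R_{\theta,\theta}=R_{\lambda,\lambda}+R_{\theta,f}+R_{f,\lambda}.
\end{equation}

\begin{lemma}
\label{lem:model}
We have $R_{\lambda,\lambda}(n)\gg T$ for all but $O(X/L)$ even
$n\in(X,2X]$.
\end{lemma}

\begin{proof}
Fix $n$ and $p$, so that $t$ runs over an interval of length $U/p^2\asymp W$.
Expanding $\lambda(t)\lambda(n-p^2t)$, we meet the frequencies
$a/q-a'p^2/q'$. As $p>Q$, such a frequency is an integer just when $q=q'$ and
$a\equiv a'p^2\pmod q$. Each of the others gives a geometric sum of size
$O(Q^2)$. Therefore
\[
R_{\lambda,\lambda}(n)=\sum_p(\log p)\left(\frac U{p^2}{\mathfrak S}_Q(n)
+O(Q^4)\right),\qquad
{\mathfrak S}_Q(n)=\sum_{q\le Q}\frac{\mu(q)^2c_q(n)}{\varphi(q)^2}.
\]
The completed series ${\mathfrak S}(n)$ is the Goldbach singular series. For
even $n$ it is at least $2\prod_{\ell>2}(1-(\ell-1)^{-2})>1$, the product
being over primes. Since $|c_q(n)|\le\gcd(n,q)$,
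\[
\sum_{n\le2X}|{\mathfrak S}(n)-{\mathfrak S}_Q(n)|
\le2X\sum_{q>Q}\frac{d(q)}{\varphi(q)^2}\ll XQ^{-1/2}.
\]
So ${\mathfrak S}_Q(n)\ge\frac12$ for all but $O(X/L)$ even $n\le2X$. Since
$W=Q^5$, for these $n$ we have $R_{\lambda,\lambda}(n)\gg PW=T$.
\end{proof}

For the second term of \eqref{eq:split}, let
\[
S(\alpha)=\sum_{p,t}(\log p)\theta(t)e(\alpha p^2t),\qquad
J(\alpha)=\int_{|\beta|\le1/(2U)}|S(\alpha+\beta)|^2\,d\beta.
\]
Call $\alpha$ {\it major} if $|\alpha-a/q|\le Q/U$ for some fraction $a/q$
with $q\le Q$, and {\it minor} otherwise.

\begin{lemma}
\label{lem:local}
We have $J(\alpha)\ll TL^4$ for all $\alpha$, and $J(\alpha)\ll TL^{-2}$ for
minor $\alpha$.
\end{lemma}

\begin{proof}
Let $K(h)=\max\{1-|h|/U,0\}$. The Fourier transform of
$(\sin(\pi U\beta)/(\pi U\beta))^2$ is $K/U$, and this function of $\beta$ is
$\gg1$ on the range of integration. So $J(\alpha)\ll E/U$, where
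\[
E=\sum_{t_1,t_2}\theta(t_1)\theta(t_2)\sum_{p_1,p_2}(\log p_1)(\log p_2)\,
e\big(\alpha(p_1^2t_1-p_2^2t_2)\big)K(p_1^2t_1-p_2^2t_2).
\]
Apply the Cauchy--Schwarz inequality in $t_1,t_2$, using
$\sum\theta(t_1)^2\theta(t_2)^2\ll T^2L^4$, and expand the square with new
variables $p_3,p_4$. Since $U/X\ll1/P$, a term vanishes unless
$p_1^2t_1/(p_2^2t_2)$ and $p_3^2t_1/(p_4^2t_2)$ are both $1+O(1/P)$. This
forces $p_4=p_2p_3/p_1+O(1)$. So for given $p_1,p_3$ there are $O(PT)$ choices
of $p_2,p_4,t_2$.

For each of these, the sum over $t_1$ has the linear phase
$\alpha(p_1^2-p_3^2)t_1$. Its weight, apart from the four logarithms, has
total variation $O(1)$ and is supported on an interval of length $O(W)$. Thus
\[
E^2\ll L^8T^3P\,\Sigma,\qquad
\Sigma=\sum_{p_1,p_3}\min\big\{W,\|\alpha(p_1^2-p_3^2)\|^{-1}\big\}.
\]
As $T=WP$ and $U\asymp PT$, this says that
\begin{equation}
\label{eq:J}
J(\alpha)\ll TL^4\left(\frac{\Sigma}{P^2W}\right)^{1/2}.
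\end{equation}
The trivial bound $\Sigma\ll P^2W$ gives the first assertion.

Now let $\alpha$ be minor. By Dirichlet's approximation theorem there is a
reduced fraction $a/q$ with $q\le U/Q$ and
$|\alpha-a/q|\le Q/(qU)\le q^{-2}$, and we must have $q>Q$. The usual estimate,
obtained by cutting the range into blocks of length $q$, gives
\[
\sum_{h\le3P^2}\min\{W,\|\alpha h\|^{-1}\}
\ll\left(\frac{P^2}q+1\right)(W+q\log q)\ll\frac{P^2WL}Q .
\]
A positive integer $h$ has at most $d(h)$ representations as $p_1^2-p_3^2$,
and $\sum_{h\le3P^2}d(h)^2\ll P^2L^3$. Another use of Cauchy--Schwarz gives
\[
\Sigma\ll PW+\left(P^2L^3\cdot W\cdot\frac{P^2WL}Q\right)^{1/2}
\ll P^2WL^{-12}.
\]
With \eqref{eq:J}, this is the second assertion.
\end{proof}

\begin{corollary}
\label{cor:u}
We have $\sum_n|R_{\theta,f}(n)|^2\ll XT^2/L$.
\end{corollary}

\begin{proof}
Let $F(\alpha)=\sum_uf(u)e(\alpha u)$. Cut $[0,1]$ into $2U$ closed intervals
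of equal length, and let $\alpha_j$ maximize $|F|$ on the $j$th one. By
Parseval's identity,
\[
\sum_n|R_{\theta,f}(n)|^2=\int_0^1|S(\alpha)F(\alpha)|^2\,d\alpha
\le\sum_j|F(\alpha_j)|^2J(\alpha_j).
\]
Each arc of length $1/U$ contains $O(1)$ of the $\alpha_j$, so the large sieve
and \eqref{eq:L2} give $\sum_j|F(\alpha_j)|^2\ll U^2L$. By Lemma
\ref{lem:local}, the minor $\alpha_j$ contribute $O(U^2T/L)=O(XT^2/L)$.

There are $O(Q^3)$ major $\alpha_j$. At each of them $F(\alpha_j)\ll_A
QUL^{-A}$, by \eqref{eq:SW} and partial summation. So they contribute
$O_A(Q^5U^2TL^{4-2A})$, which is acceptable when $A$ is large.
\end{proof}

For the last term of \eqref{eq:split} we need a standard consequence of the
Vinogradov--Korobov zero-free region for Dirichlet $L$-functions, see
\cite[Section 2]{MRT}. For each $A$ there is an $A'>0$ such that, uniformly for
$q\le Q$ and all residues $c$,
\begin{equation}
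\label{eq:VK}
G(\tau):=\sum_{p\equiv c\ ({\rm mod}\ q)}p^{-2i\tau}\log p\ll_A PL^{-A}
\qquad(L^{A'}\le|\tau|\le X).
\end{equation}

\begin{lemma}
\label{lem:t}
We have $\sum_n|R_{f,\lambda}(n)|^2\ll XT^2/L$.
\end{lemma}

\begin{proof}
Expand $\lambda(n-p^2t)$, and for each frequency $a/q$ sort the primes $p$ by
their residue $c$ modulo $q$. This bounds $|R_{f,\lambda}(n)|$ by a
combination, with nonnegative coefficients independent of $n$ and of sum at
most $Q^2$, of the quantities
\[
\Big|\sum_{n-2U\le m<n-U}b_m\Big|,\qquad
b_m=\sum_{\substack{p^2t=m\\p\equiv c\ ({\rm mod}\ q)}}(\log p)f(t)e(-ac^2t/q).
\]
Fix $a,q,c$ and let $B(x)=\sum_{m\le x}b_m$. By Minkowski's inequality, it is
enough to show for each fixed $A$ that
\begin{equation}
\label{eq:goal}
\Delta:=\int_{-\infty}^\infty|B(x+U)-B(x)|^2\,dx\ll_A XT^2L^{1-2A}.
\end{equation}

We use an averaging device of Saffari and Vaughan \cite{SV}. Write
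\[
B(x+U)-B(x)=\big(B(x+z)-B(x)\big)-\big(B(x+z)-B(x+U)\big)
\]
and average over $2U\le z\le3U$. This gives
\[
\Delta\ll\frac1U\int_U^{3U}\!\!\int_{-\infty}^\infty|B(x+z)-B(x)|^2\,dx\,dz.
\]
The $b_m$ are supported on $(X/5,8X]$, so only $x\asymp X$ matters.
Substitute $x=e^y$ and $x+z=e^{y+\delta}$. The Jacobian is $O(X^2)$, and
$0<\delta\ll U/X\ll1/P$. Plancherel's theorem in the variable $y$ now gives
\[
\Delta\ll X\int_{-\infty}^\infty\Big|\sum_mb_mm^{-i\tau}\Big|^2
\omega(\tau)\,d\tau,\qquad \omega(\tau)=\min\{P^{-2},\tau^{-2}\}.
\]
The Dirichlet polynomial here is $G(\tau)Z(\tau)$, where
\[
Z(\tau)=\sum_tf(t)e(-ac^2t/q)t^{-i\tau}.
\]

We always have $G(\tau)\ll P$. By the mean value theorem and \eqref{eq:L2},
$\int_{-V}^V|Z|^2\,d\tau\ll(V+T)TL$ for $V>0$. Summing over dyadic ranges, we
get
\[
\int_{-\infty}^\infty|Z|^2\omega\,d\tau\ll\frac{T^2L}{P^2},\qquad
\int_{|\tau|>X}|Z|^2\omega\,d\tau\ll\frac{TL}X .
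\]
So the range $|\tau|>X$ contributes $O(L)$ to $\int|GZ|^2\omega\,d\tau$, and
by \eqref{eq:VK} the range $L^{A'}\le|\tau|\le X$ contributes
$O_A(T^2L^{1-2A})$. For $|\tau|<L^{A'}$, partial summation and \eqref{eq:SW},
with $A+2A'$ in place of $A$, give $Z(\tau)\ll_A TL^{-A-A'}$. This range
therefore contributes $O_A(T^2L^{-2A})$, and we have \eqref{eq:goal}.
\end{proof}

By Lemma \ref{lem:model} there is a constant $\kappa>0$ such that
$R_{\lambda,\lambda}(n)\ge\kappa T$ for all but $O(X/L)$ even $n\in(X,2X]$. By
Corollary \ref{cor:u} and Lemma \ref{lem:t}, only $O(X/L)$ integers $n$ have
$|R_{\theta,f}(n)|$ or $|R_{f,\lambda}(n)|$ larger than $\kappa T/3$. For every
other even $n\in(X,2X]$, \eqref{eq:split} shows that $R_{\theta,\theta}(n)>0$,
and so $n=p^2t+u$ with $p,t,u$ all prime. This proves Proposition
\ref{prop:primes}.

\end{document}
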